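\documentclass[leqno,10pt,oneside]{amsart}
\usepackage{amssymb,amsthm,mathtools,esint,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\dx}{\,dx}
\newcommand{\e}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\vrho}{\varrho}
\newcommand{\M}{\mathcal M}
\newcommand{\Sh}{\mathcal S}
\newcommand{\bi}{\mathbf i}
\newcommand{\dimH}{\dim_{\mathcal H}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Stable fractal singularities]{Stable fractal singularities for analytic
vectorial local and local-nonlocal problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 49N60; Secondary 35B65, 35J47, 35R11}

\begin{document}

\begin{abstract}
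We prove that minimizers of uniformly convex vectorial integrals can have Cantor
singular sets, of dimension arbitrarily close to $n-2$, that survive every small
perturbation of the integrand and of the boundary datum. In particular, regularity
is not generic, and such sets occur for polynomial integrands and for analytic
local-nonlocal systems.
\end{abstract}

\maketitle

\section{Introduction}

Vector-valued solutions of elliptic problems are in general regular only outside a
closed singular set. The basic example is given by the minimizers of
\begin{equation}\label{functional}
w\longmapsto\int_\Omega F(Dw)\dx,\qquad w:\Omega\subset\R^n\to\R^N,
\end{equation}
with $F$ smooth and uniformly convex, which is the vectorial form of Hilbert's
nineteenth problem. The theory begun by Morrey \cite{Mo68} and Giusti \& Miranda
\cite{GM} shows that the singular set has Hausdorff dimension smaller than $n-2$
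when $\partial^2F$ is bounded and uniformly continuous; see \cite{Gia,Min}.
Dimension estimates have lately been proved for nonlocal systems by De Filippis,
Mingione \& Nowak \cite{DMN1,DMN2} and for quasiconvex integrals in \cite{DKMS}.
Antonini \& Baroni \cite{AB} obtained the bound $n-2-\zeta$, with $\zeta>0$, for a
class of mixed systems modeled on
\begin{equation}\label{mixed}
-\Div\big(A(v)Dv\big)+(-\Delta)^sv=0 .
\end{equation}

Singularities do occur. After De Giorgi's linear example \cite{DG}, singular
minimizers of \eqref{functional} were found by Ne\v cas \cite{Ne77} in high
dimension, by \v Sver\'ak \& Yan \cite{SY1,SY2} for $n\ge3$, and by Mooney \& Savin
\cite{MS} for $n=3$, $N=2$. These maps are homogeneous and solve problems designed
around them. They leave open two questions, of a kind already raised in \cite{Gia}.
Is regularity generic, so that a small change of the data removes the singular set,
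or at least makes it smaller? And if the data are real analytic, as in Hilbert's
formulation, must the singular set have an analytic structure, for instance be
semianalytic? Generic improvement is known for area-minimizing hypersurfaces
\cite{HS,CMS} and for the obstacle problem \cite{FRS}.

\medskip

We answer both questions in the negative, in every dimension $n\ge3$:
\begin{itemize}
\item Cantor singular sets occur for an \emph{open} set of integrands and boundary
data, and their dimension can be kept as close to $n-2$ as we wish
(Theorems \ref{thm:model} and \ref{thm:main});
\item they occur for \emph{polynomial} uniformly convex integrands with real
analytic boundary values (Theorem \ref{thm:poly});
\item they occur for \eqref{mixed}, for every $s\in(0,1)$, with real analytic
coefficients (Theorem \ref{thm:mixed}).
\end{itemize}

The closest earlier work is that of \v Sver\'ak \& Yan \cite{SY1,SY2}. From it we
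take the idea of making the derivative of $F$ agree with that of a null Lagrangian
on the image of the gradient, and then extending $F$ convexly. A recent singular
minimizer for a polyconvex integrand in the plane is due to Guerra \& Tione
\cite{GT}. Large singular sets are known for linear systems with measurable
coefficients \cite{JMS} and for fully nonlinear equations \cite{Chu}. Fractal ones
are known for minimal submanifolds in specially chosen smooth metrics
\cite{Sim,Liu}. Stable point singularities are known for harmonic maps into the
sphere \cite{HL}, where the topology of the target protects them. For
\eqref{functional} there is no constraint on the target, and we are not aware of
any earlier singularity proved to be stable.

\medskip

We now fix the setting. An integrand $F\in C^\infty(\R^{N\times n})$ is called
\emph{regular} if, for some $\Lambda\ge1$,
\begin{equation}\label{regular}
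\Lambda^{-1}I\le\partial^2F(\xi)\le\Lambda I\qquad\text{for all }\xi\in\R^{N\times n}.
\end{equation}
For each $\phi\in W^{1,2}(B_1;\R^N)$, the functional \eqref{functional} then has a
unique minimizer in $\phi+W^{1,2}_0(B_1;\R^N)$, characterized by
$\Div\partial F(Du)=0$. We denote by $\Sing(u)$ the set of points having no
neighborhood in which $Du$ is continuous. A Cantor set is a set homeomorphic to the
ternary one. Our two model results are the following.

\begin{theorem}[Stable singular sets]\label{thm:model}
Let $n\ge3$ and $0<d<n-2$. There exist $N$, a regular integrand $F$ and a Lipschitz
map $u_0:B_1\to\R^N$ such that, for every $\eta>0$, there is $\delta>0$ with the
following property. Let $G$ be a regular integrand and $\phi\in W^{1,2}(B_1;\R^N)$,
with
\[
\sup|\partial^2G-\partial^2F|\le\delta,\qquad\|D\phi-Du_0\|_{L^2(B_1)}\le\delta .
\]
Then the minimizer $u$ of $\int_{B_1}G(Dw)\dx$ with boundary datum $\phi$ is
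Lipschitz in $B_{1/2}$, and $\Sing(u)\cap B_{1/2}$ is a Cantor set whose Hausdorff
dimension differs from $d$ by at most $\eta$.
\end{theorem}

\begin{theorem}[Polynomial integrands]\label{thm:poly}
Let $n\ge3$, $0<d<n-2$ and $\eta>0$. There exist $N$, a polynomial $P$ on
$\R^{N\times n}$ with $\partial^2P\ge I$ everywhere, and a real analytic map
$\phi:\partial B_1\to\R^N$ with the following property. The unique minimizer of
$\int_{B_1}P(Dw)\dx$ with boundary values $\phi$ is Lipschitz, its singular set is
a Cantor set $\Sigma\subset B_1$ with $|\dimH\Sigma-d|\le\eta$, and it is real
analytic in $\overline B_1\setminus\Sigma$.
\end{theorem}

Thus neither generic data nor analytic data lower the exponent $n-2$ in the classical
estimate. A compact semianalytic set has finitely many connected components, so
$\Sigma$ is not semianalytic; choosing $d$ and $\eta$ suitably, its dimension is not
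an integer. We point out two limitations. The target dimension $N$ is large and
depends on $n$ and $d$. Moreover, once the integrand is perturbed, we determine the
dimension of the singular set only up to the error $\eta$.

\subsection*{Outline of the proof}
We first build a family of self-similar Lipschitz maps whose gradients lie on a
smooth manifold $\M\subset\R^{N\times n}$, along whose secants a quadratic null
Lagrangian $L$ is positive. These maps are sums of rescaled copies of one compactly
supported block. Since $L$ has zero average on such a block, it must be negative
somewhere. We move its negative part far away along straight lines, where the
previous generation absorbs it. This works exactly when $d<n-2$. Each copy also
records its ancestry in a variable $h\in\R^n$, as in Smale's solenoid \cite{Sma},
and this keeps $\M$ embedded.

The main point is stability. Near $\M$ the integrand is $L$ plus a multiple of
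$\dist(\cdot,\M)^2$, and the multiple is at our disposal. We take it very large on
the part of $\M$ that corresponds to one spherical shell in each generation. For the
linearized system, this shell is a stiff layer inside a soft material. By a
Korn-type inequality it can only move by a translation, a dilation, or a change of
$h$, and these are deformations through exact solutions. All other perturbations are
damped by as large a factor as we like on crossing the shell. Hence a solution that
is close to a model in one ball is even closer to slightly displaced models in the
balls of the next generation. We iterate this excess decay modulo exact solutions,
in the spirit of Allard \& Almgren \cite{AA}.

\subsection*{Plan of the paper}
Section \ref{sec:main} contains the general statements and Section \ref{sec:prel}
the preliminaries. The block is constructed in Section \ref{sec:block}, and the
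models and the integrand in Section \ref{sec:models}. Excess decay is proved in
Section \ref{sec:decay} and iterated in Section \ref{sec:sing}. Section
\ref{sec:analytic} treats analytic and local-nonlocal problems.

\section{Main results}\label{sec:main}

The singular set persists under perturbations that need be neither variational nor
continuous. For a ball $B$ and $Y\in L^2(B)$, we write $(Y)_B$ for the average and
\[
E(Y;B):=\Big(\fint_B|Y-(Y)_B|^2\dx\Big)^{1/2}.
\]

\begin{theorem}[Stability]\label{thm:main}
Let $n\ge3$ and $0<d<n-2$. There exist $N$, $M>0$, a regular integrand $F$ with
$\partial^2F$ constant outside a compact set, and a solution $u_0$ of
$\Div\partial F(Du_0)=0$ in $B_1$ with $|Du_0|\le M$, such that for all
$\eta,\beta\in(0,1)$ there is $\delta>0$ with the following property. Let
$u\in\phi+W^{1,2}_0(B_1;\R^N)$, where $\|D\phi-Du_0\|_{L^2(B_1)}\le\delta$.
\begin{enumerate}
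\item[(i)] Suppose that, for some measurable field $f$,
\begin{equation}\label{perturbed}
\Div\big(\partial F(Du)+f\big)=0\quad\text{in }B_1,\qquad|f|\le\delta(1+|Du|).
\end{equation}
Then $\|Du-Du_0\|_{L^2(B_1)}\le1$, and there is a Cantor set $\Sigma\subset B_{1/4}$
with $|\dimH\Sigma-d|\le\eta$ such that
\[
\limsup_{\vrho\to0}E(Du;B_\vrho(x))>0\qquad\text{for every }x\in\Sigma .
\]
In particular $\Sigma\subseteq\Sing(u)$. If $f=0$, then $\dimH\Sigma=d$.
\item[(ii)] Suppose that $G\in C^2(\R^{N\times n})$ and
\begin{equation}\label{perturbed2}
\Div\big(\partial G(Du)+g\big)=0\quad\text{in }B_1,\qquad
\sup|\partial^2G-\partial^2F|\le\delta,\qquad[g]_{C^{0,\beta}(B_1)}\le\delta .
\end{equation}
Then \eqref{perturbed} holds for a suitable $f$, we have $|Du|\le M$ a.e.\ in
$B_{1/2}$, and $Du$ is locally H\"older continuous in $B_{1/2}\setminus\Sigma$. In
particular $\Sing(u)\cap B_{1/2}=\Sigma$.
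\end{enumerate}
\end{theorem}

Theorem \ref{thm:model} is part (ii) with $g=0$. Part (i) applies to every system
$\Div a(x,u,Du)=0$ with $|a(x,u,\xi)-\partial F(\xi)|\le\delta(1+|\xi|)$.
Analyticity is also compatible with \eqref{regular}.

\begin{theorem}[Analytic regular integrands]\label{thm:entire}
The integrands $G$ admitted in Theorem \ref{thm:model} include real analytic ones
whose derivatives of every order $\ge2$ are bounded, and the admitted boundary data
include polynomials.
\end{theorem}

Finally, the margin $\zeta$ in the estimate of \cite[Theorem 1.1]{AB} has no positive
lower bound in terms of $n$ and $s$ alone. This holds even for autonomous analytic
coefficients, the fractional Laplacian, and zero right-hand side.

\begin{theorem}[Local-nonlocal systems]\label{thm:mixed}
Let $n\ge3$, $s\in(0,1)$, $0<d<n-2$ and $\eta>0$. There exist $N$, a ball $\Omega$,
a real analytic, bounded, Lipschitz and uniformly positive definite symmetric field
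$A:\R^N\to\R^{nN\times nN}$, and a weak solution
$v\in W^{1,2}_{\rm loc}(\Omega;\R^N)\cap L^\infty(\R^n;\R^N)$ of \eqref{mixed} in
$\Omega$, whose set of essential discontinuity points in $\Omega$ is a Cantor set
$\Sigma$ with $|\dimH\Sigma-d|\le\eta$.
\end{theorem}

\section{Notation and preliminary results}\label{sec:prel}

\subsection{Notation and standard facts}
Balls with no indicated center are centered at the origin. The letter $c$ stands for
a constant $\ge1$ that may change from line to line. By a \emph{null Lagrangian} we
mean a linear combination $L$ of $2\times2$ minors. It satisfies
\begin{equation}\label{null}
\Div\partial L(Dw)=0\qquad\text{for every }w\in W^{1,2}_{\rm loc}.
\end{equation}

We use two classical inequalities. The first is Meyers' estimate
\cite[Chapter V]{Gia}. If $A$ is measurable, $\Lambda^{-1}I\le A\le\Lambda I$, and
$\Div(AD\vphi)=0$ in $B_b$, then for $a<b$
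\begin{equation}\label{meyers}
\|D\vphi\|_{L^q(B_a)}\le c\|D\vphi\|_{L^2(B_b)},
\end{equation}
where $q\in(2,4]$ and $c$ depend only on $n,N,\Lambda,a,b$. The second is Ne\v cas'
inequality \cite{Ne66,AG}. If $\Sh$ is a smooth bounded connected open set,
$m\in\{0,1\}$ and $w\in H^{-m}(\Sh)$, then
\begin{equation}\label{necas}
\inf_{a\in\R}\|w-a\|_{H^{-m}(\Sh)}\le c(\Sh)\|Dw\|_{H^{-m-1}(\Sh)}.
\end{equation}

\subsection{Convex extension}
The next lemma is a variant of the extension used in \cite{SY1}.

\begin{lemma}\label{lem:ext}
Let $F_1$ be smooth near a compact set $\Gamma\subset\R^{N\times n}$. Assume that,
for some $c_*>0$ and all $X,Y\in\Gamma$,
\[
\partial^2F_1(X)\ge c_*I,\qquad
F_1(Y)-F_1(X)-\langle\partial F_1(X),Y-X\rangle\ge c_*|Y-X|^2 .
\]
Then there is a regular integrand $F$ that equals $F_1$ near $\Gamma$, with
$\partial^2F$ constant outside a compact set.
\end{lemma}

\begin{proof}
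The second inequality holds with $a=c_*/4$ in place of $c_*$ for all $X,Y$ in a small
compact neighborhood $\Gamma'$ of $\Gamma$. This follows from Taylor's formula when
$|X-Y|$ is below a fixed threshold, and from continuity otherwise. For $b$ large, set
\[
H(Y):=\max\Big\{2a|Y|^2-b,\
\sup_{X\in\Gamma'}\big[F_1(X)+\langle\partial F_1(X),Y-X\rangle+a|Y-X|^2\big]\Big\}.
\]
Then $H-a|\cdot|^2$ is convex, $H=F_1$ on $\Gamma'$, and $H=2a|\cdot|^2-b$ outside a
compact set. Let $H_t$ be a standard mollification of $H$, and let
$\zeta\in C_c^\infty({\rm int}\,\Gamma')$ equal $1$ near $\Gamma$. We have
$\partial^2H_t\ge2aI$, and $H_t\to H$ in $C^2$ near the support of $\zeta$. Hence
$F=H_t+\zeta(H-H_t)$ has the required properties for $t$ small.
\end{proof}

\subsection{Linearization and $\e$-regularity}
In this paragraph $F$ is regular, $\partial^2F$ is Lipschitz, and constants depend on
$F$. If $\Div(\partial F(Du)+f)=0$ in a ball $B$, and $v$ solves
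$\Div\partial F(Dv)=0$ in $B$ with the same boundary values, then testing with $u-v$
gives
\begin{equation}\label{comparison}
\|Du-Dv\|_{L^2(B)}\le\Lambda\|f\|_{L^2(B)}.
\end{equation}

\begin{lemma}\label{lem:lin}
There is $q>2$ with the following property. If
$\Div\partial F(Dv)=\Div\partial F(Dw)=0$ in $B_1$, there exists a solution $\vphi$
of $\Div(\partial^2F(Dw)D\vphi)=0$ in $B_{7/8}$ with
\[
\|Dv-Dw-D\vphi\|_{L^2(B_{7/8})}\le c\|Dv-Dw\|_{L^2(B_1)}^{q/2}.
\]
\end{lemma}

\begin{proof}
The map $\psi=v-w$ solves a linear system with coefficients
$\int_0^1\partial^2F(Dw+tD\psi)\,dt$, so it satisfies \eqref{meyers}. Moreover
\[
|\partial F(Dv)-\partial F(Dw)-\partial^2F(Dw)D\psi|
\le c\min\{|D\psi|,|D\psi|^2\}\le c|D\psi|^{q/2}.
\]
Take for $\vphi$ the solution that equals $\psi$ on $\partial B_{7/8}$, and test with
$\psi-\vphi$.
\end{proof}

\begin{lemma}\label{lem:epsreg}
For $\beta\in(0,1)$ there are $\e_1,\delta_1>0$ with the following property. Let $u$
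satisfy \eqref{perturbed2} with $\delta\le\delta_1$, and let $E(Du;B)<\e_1$ for some
ball $B=B_\vrho(x)\Subset B_1$. Then $Du$ is H\"older continuous near $x$, and
$|Du(x)-(Du)_B|\le1$.
\end{lemma}

\begin{proof}
Put $E=E(Du;B)$ and $\xi=(Du)_B$. Subtracting constants, we see that
$\Div(\partial F(Du)+f)=0$ in $B$ with $|f|\le\delta(|Du-\xi|+\vrho^\beta)$. Let $v$
be as in \eqref{comparison}. The $L^2$-mean of $Du-Dv$ is at most
$\Theta:=c\delta(E+\vrho^\beta)$. Apply Lemma \ref{lem:lin}, rescaled, with
$Dw\equiv\xi$, and use the interior estimates for systems with constant coefficients.
For $\tau\le1/2$ this gives
\[
E(Du;\tau B)\le c\tau(E+\Theta)+c\tau^{-n/2}\big[(E+\Theta)^{q/2}+\Theta\big].
\]
Choose $\tau$, then $\e_1$, then $\delta_1$, so small that $E\le\e_1$ implies
$E(Du;\tau B)\le\frac12E+\frac12\e_1\vrho^\beta$. By iteration,
$E(Du;\tau^mB)\le c\e_1\theta^m$, where $c$ and $\theta<1$ depend only on $\tau$ and
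$\beta$. The hypothesis is open in $x$, so Campanato's criterion gives H\"older
continuity near $x$. Summing the differences of the averages gives
$|Du(x)-\xi|\le c(\tau,\beta)\e_1$, which is at most $1$ if $\e_1$ was chosen small.
\end{proof}

\section{The building block}\label{sec:block}

Fix $n\ge3$ and $d\in(0,n-2)$. In this section $c$ depends only on $n$. Let $\ell$ be
a large integer. Choose points $x_1,\dots,x_\ell\in B_{1/16}$ at mutual distance at
least $\rho=\ell^{-1/n}/c\le1/16$, and set
\[
\lambda:=\ell^{-1/d},\qquad S_j(y):=x_j+\lambda y,\qquad R:=\frac{\rho}{4\lambda}.
\]
The balls $S_j(B_R)=B_{\rho/4}(x_j)$ are disjoint and contained in $B_{1/8}$. The
assumption $d<n-2$ enters through
\begin{equation}\label{small}
R^{-n}\lambda^{-2}=c\,\ell\lambda^{n-2}\longrightarrow0\qquad\text{as }\ell\to\infty .
\end{equation}
A constant $R_0=R_0(n)\ge4$ is fixed in the next proof, and we always assume
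$R>6R_0$. Put
\[
\mathcal O:=B_R\setminus\bigcup_jS_j(\overline B_3),\qquad
\mathcal G:=\overline B_{R_0}\setminus\bigcup_jS_j(B_{R_0}),\qquad
\Sh:=\{1/2<|y|<3/4\}.
\]
For $\omega\ge1$ we write $\Delta_\omega(x,y):=\min\{1,\omega^2|x-y|^2\}$.

\begin{proposition}\label{prop:block}
There is $c_1=c_1(n)$ such that, for all large $\ell$, there exist $\omega\ge1$,
$N_0$, a map $U\in C_c^\infty(\mathcal O;\R^{N_0})$ and a null Lagrangian $L_0$ on
$\R^{N_0\times n}$ satisfying
\begin{equation}\label{block}
L_0\big(DU(x)-DU(y)\big)\ge
\begin{cases}
-c_1R^{-n}\Delta_\omega(x,y)&\text{for all }x,y\in\R^n,\\
c_1^{-1}\Delta_\omega(x,y)&\text{for all }x\in\mathcal G,\ y\in\R^n.
\end{cases}
\end{equation}
Moreover, each monomial $y_i$ and $y_iy_j$ coincides on $\Sh$ with a component of $U$.
\end{proposition}

\begin{proof}
\emph{Step 1: Transport along lines.} Let $d\theta$ be the uniform probability on the
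unit sphere $\mathbb S^{n-1}$, and let $P_\theta$ be the orthogonal projection onto
$\theta^\perp$. Take smooth functions $\zeta_0,\zeta_1$ with values in $[0,1]$, where
$\zeta_0=0$ on $[0,4]$, $\zeta_0=1$ on $[5,\infty)$,
$\zeta_1\in C_c^\infty(B_{3R_0})$, and $\zeta_1=1$ on $B_{2R_0}$. Define
\begin{gather*}
\mu^+(p,\theta):=\zeta_1(p)\prod_j\zeta_0\Big(\frac{|P_\theta(p-x_j)|}\lambda\Big),
\qquad
\mu^-(p,\theta):=\fint_{R/4}^{R/2}\mu^+(p-t\theta,\theta)\,dt,\\
V(p,\theta):=\fint_{R/4}^{R/2}\int_0^t\mu^+(p-t'\theta,\theta)\,dt'\,dt .
\end{gather*}
The product over $j$ is constant along lines parallel to $\theta$, so $V=0$ when
$|p-x_j|\le4\lambda$. Hence $V\in C_c^\infty(\mathcal O\times\mathbb S^{n-1})$, and
\[
\theta\cdot D_pV=\mu:=\mu^+-\mu^- .
\]
Polar coordinates centered at $p$ give
\begin{equation}\label{muminus}
\int\mu^-(p,\theta)\,d\theta\le cR^{-n}\qquad\text{for all }p\in\R^n.
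\end{equation}
We claim that
\begin{equation}\label{muplus}
\big|\{\theta:\mu^+(p,\theta)=1\}\big|\ge\tfrac12\qquad
\text{if }|p|\le2R_0\text{ and }\min_j|p-x_j|\ge R_0\lambda/2 .
\end{equation}
The directions with $|P_\theta(p-x_j)|<5\lambda$ have measure at most
$c(\lambda/|p-x_j|)^{n-1}$, with $c$ independent of $R_0$. At most one $x_j$ lies in
$B_{\rho/2}(p)$. Its contribution is at most $cR_0^{1-n}\le1/4$, and this fixes $R_0$.
For the other points,
$|p-x_j|^{1-n}\le c\rho^{-n}\int_{B_{\rho/2}(x_j)}|p-x|^{1-n}\dx$. These balls are
disjoint and lie in $B_1$, so the total contribution is at most
$c\ell\lambda^{n-1}$. By \eqref{small}, this is at most $1/4$ for $\ell$ large.

\smallskip
\emph{Step 2: A kernel concentrated near the diagonal.} Write $p=(x+y)/2$ and
$z=x-y$, and let $Z(z):=z/\big((n-1)\sqrt{1+|z|^2}\big)$. Let $\zeta_2$ be a cut-off
function equal to $1$ near $0$, with support so small that the functions
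\[
w_{ij}(x,y):=\frac{\zeta_2(z)}{\omega}\int V(p,\theta)\,Z_i(\omega P_\theta z)\,
\theta_j\,d\theta
\]
belong to $C_c^\infty(\mathcal O\times\mathcal O)$. Set
\begin{equation}\label{kernel}
\begin{gathered}
\mathsf g:=\sum_{i,j}(\partial_{x_i}\partial_{y_j}-\partial_{x_j}\partial_{y_i})w_{ij}
=\sum_{i,j}(\partial_{z_i}\partial_{p_j}-\partial_{z_j}\partial_{p_i})w_{ij},\\
\mathsf k(x,y):=\mathsf g(x,x)+\mathsf g(y,y)-\mathsf g(x,y)-\mathsf g(y,x).
\end{gathered}
\end{equation}
The field $z\mapsto\omega^{-1}Z(\omega P_\theta z)$ is constant in the direction
$\theta$. Its divergence is $\psi(\omega|P_\theta z|)$, where
\[
\psi(t)=(1+t^2)^{-1/2}-\frac{t^2}{n-1}(1+t^2)^{-3/2}.
\]
Note that $0<\psi(t)\le(1+t^2)^{-1/2}$ and
$c^{-1}\min\{1,t^2\}\le1-\psi(t)\le c\min\{1,t^2\}$. Therefore
\[
\mathsf g(x,y)=\zeta_2(z)\int\mu(p,\theta)\,\psi(\omega|P_\theta z|)\,d\theta
+O(\omega^{-1}),
\]
and the error vanishes where $D\zeta_2=0$. Here and below, $O(\cdot)$ and $o(\cdot)$
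refer to $\omega\to\infty$ with $\ell$ fixed, uniformly in $x,y$. In particular
$\mathsf g(x,x)=\bar\mu(x):=\int\mu(x,\theta)\,d\theta$.

If $|z|\ge\omega^{-1/2}$, then $\Delta_\omega=1$ and
$\mathsf k(x,y)=\bar\mu(x)+\bar\mu(y)+o(1)$. By \eqref{muminus} and \eqref{muplus},
$\bar\mu\ge-cR^{-n}$ everywhere and $\bar\mu\ge\frac12-cR^{-n}$ on $\mathcal G$.

If $|z|\le\omega^{-1/2}$ and $\omega$ is large, then
\[
\mathsf k(x,y)=\big[\bar\mu(x)+\bar\mu(y)-2\bar\mu(p)\big]
+2\int\mu(p,\theta)\big(1-\psi(\omega|P_\theta z|)\big)\,d\theta .
\]
The bracket is $O(|z|^2)$, and $|z|^2\le\omega^{-1}\Delta_\omega$. The contribution
of $\mu^-$ is at least $-cR^{-n}\Delta_\omega$, and that of $\mu^+$ is nonnegative.
If $x\in\mathcal G$, then \eqref{muplus} applies to $p$. Discarding a set of
directions of measure at most $1/4$, we have $|P_\theta z|\ge|z|/c$. So in this case
the contribution of $\mu^+$ is at least $\Delta_\omega/c$.

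Taking first $\ell$ and then $\omega$ large, we conclude that $\mathsf k$ satisfies
the two lower bounds in \eqref{block}, with a constant depending only on $n$.

\smallskip
\emph{Step 3: Reduction to finite rank.} Using Weierstrass' theorem and cut-off
functions, approximate each $w_{ij}$ in $C^4$ by a finite sum
$\tilde w_{ij}=\sum_\alpha a^\alpha_{ij}(x)\,b^\alpha_{ij}(y)$, with
$a^\alpha_{ij},b^\alpha_{ij}\in C_c^\infty(\mathcal O)$. Let $U$ have all these
functions as components, and let $L_0$ be the sum of minors for which
\[
L_0(DU)=\sum_{i,j,\alpha}\big(\partial_ia^\alpha_{ij}\,\partial_jb^\alpha_{ij}
-\partial_ja^\alpha_{ij}\,\partial_ib^\alpha_{ij}\big).
\]
Define $\tilde{\mathsf g},\tilde{\mathsf k}$ from $\tilde w_{ij}$ by \eqref{kernel}.
Then $L_0(DU(x)-DU(y))=\tilde{\mathsf k}(x,y)$. Since $\mathsf k$ is a mixed second
difference of $\mathsf g$,
\[
|\tilde{\mathsf k}-\mathsf k|\le c\|\tilde{\mathsf g}-\mathsf g\|_{C^2}
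\min\{1,|x-y|^2\}\le c\|\tilde{\mathsf g}-\mathsf g\|_{C^2}\,\Delta_\omega .
\]
Thus \eqref{block} holds if the approximation is fine enough. Finally, append to $U$
the monomials $y_i$ and $y_iy_j$, multiplied by a function in
$C_c^\infty(\{1/4<|y|<1\})$ that equals $1$ on $\Sh$. We let $L_0$ be independent of
these components.
\end{proof}

\section{Model maps and the integrand}\label{sec:models}

Put $c_2:=4c_1$. By \eqref{small}, we can fix $\ell$ so large that Proposition
\ref{prop:block} applies and
\begin{equation}\label{fixl}
4c_2^2R^{-n}\le\lambda^2 .
\end{equation}
From now on, constants may depend on $\ell$, $\omega$, $U$ and $L_0$.

\subsection{The gradient manifold}
For $h\in B_{1/2}\subset\R^n$, set
\[
e(h):=\big(\sqrt{1-|h|^2},h\big)\in\R^{n+1},\qquad W(y,h):=e(h)\otimes DU(y).
\]
Let $L_1$ be the sum of $n+1$ copies of $L_0$. For $e=e(h)$ and $e'=e(h')$ we have
$e\cdot e'\in[\frac12,1]$, $|h-h'|\le|e-e'|\le2|h-h'|$, and
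\[
L_1(e\otimes\xi-e'\otimes\xi')=(e\cdot e')L_0(\xi-\xi')
+\tfrac12|e-e'|^2\big(L_0(\xi)+L_0(\xi')\big).
\]
Taking the second point far away in \eqref{block} gives $L_0(DU)\ge-c_1R^{-n}$
everywhere and $L_0(DU)\ge c_1^{-1}$ on $\mathcal G$. Call
\[
\Delta:=\Delta_\omega(y,y')+|h-h'|^2\le2
\]
the \emph{gap} between $(y,h)$ and $(y',h')$. We obtain
$|W(y,h)-W(y',h')|^2\le c\Delta$ and
\begin{equation}\label{entry}
L_1\big(W(y,h)-W(y',h')\big)\ge
\begin{cases}
-c_2R^{-n}\Delta&\text{always},\\
c_2^{-1}\Delta&\text{if }y\in\mathcal G.
\end{cases}
\end{equation}

Let $b_0,b_1$ be the standard basis of $\R^2$, with indices taken modulo $2$. The
target space is $\R^N:=\R^2\otimes\R^{n+1}\otimes\R^{N_0}$, and $L$ is the sum of two
copies of $L_1$. It is a null Lagrangian. For $y$ in the open set
$\mathcal D:=B_2\setminus\bigcup_jS_j(\overline B_{7/8})$ and $h\in B_{1/2}$, define
\[
\Psi_r(y,h):=b_r\otimes W(y,h)+b_{r+1}\otimes\sum_jW(S_j^{-1}y,S_jh),\qquad
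\M:=\bigcup_{r=0,1}\Psi_r(\mathcal D\times B_{1/2}).
\]
Note that $S_j(B_{1/2})\subset B_{1/8}$. Since $U=0$ on $S_j(B_3)$, and the sum over
$j$ vanishes outside $B_{1/8}$, we have
\begin{equation}\label{overlap}
\Psi_r(S_jy,h)=\Psi_{r+1}(y,S_jh)\qquad\text{if }7/8<|y|<2 .
\end{equation}

\begin{lemma}\label{lem:manifold}
There is $c_*>0$ such that
\begin{equation}\label{secant}
L(X-X')\ge c_*|X-X'|^2\qquad\text{for all }X,X'\in\M .
\end{equation}
The set $\M$ is a smooth embedded submanifold of dimension $2n$, and each $\Psi_r$ is
a local diffeomorphism into $\M$. Distinct triples $(r,y,h)$ have the same image only
when they are related as in \eqref{overlap}.
\end{lemma}

\begin{proof}
To $X=\Psi_r(y,h)$ we attach two entries. The \emph{parent entry} is $(y,h)$, in the
block $b_r$. The \emph{child entry} is $(S_j^{-1}y,S_jh)$, in the block $b_{r+1}$,
where $x_j$ is a center nearest to $y$. Each block of $X$ is $W$ evaluated at the
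corresponding entry. At least one entry has its position in $\mathcal G$: if
$y\notin\mathcal G$, then $7/8<|S_j^{-1}y|<R_0$. Fix such an entry.

Given $X'=\Psi_{r'}(y',h')$, let $\Delta_0$ be the gap between this entry and the
entry of $X'$ in the same block. We claim that
\begin{equation}\label{twosided}
L(X-X')\ge\frac{\min\{\Delta_0,\lambda^2\}}{2c_2},\qquad
|X-X'|^2\le c\min\{\Delta_0,\lambda^2\}.
\end{equation}
If $\Delta_0\ge\lambda^2$, this follows from \eqref{entry}, \eqref{fixl} and the
boundedness of $\M$. Suppose that $\Delta_0<\lambda^2$. Then both coordinates of the
two entries differ by less than $\lambda$, and we recall that $\lambda<\rho/4$. There
are three cases.

(a) \emph{Both are parent entries.} Then $r=r'$. If neither $y$ nor $y'$ lies in a
ball $S_j(B_R)$, the other blocks of $X$ and $X'$ vanish. Otherwise $y$ and $y'$ have
the same nearest center, and the gap between the child entries is at most
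$\lambda^{-2}\Delta_0$.

(b) \emph{Both are child entries.} Then $r=r'$. If $j\ne j'$, then
$|S_jh-S_{j'}h'|\ge\rho-\lambda>\lambda$. So the two centers coincide, and the gap
between the parent entries is at most $\lambda^{-2}\Delta_0$.

(c) \emph{One is a parent entry and the other a child entry.} The position of a
parent entry has modulus less than $2$, and that of a child entry has modulus greater
than $7/8$. So both positions lie in $\{1/2<|\cdot|<3\}$. Consequently the other
block vanishes, both in $X$ and in $X'$.

In all cases, \eqref{entry} gives
$L(X-X')\ge(c_2^{-1}-c_2R^{-n}\lambda^{-2})\Delta_0$. This proves \eqref{twosided},
and hence \eqref{secant}.

If $X'=X$, then $\Delta_0=0$, which gives the last assertion of the lemma. For
$X'=\Psi_r(y',h')$ with $(y',h')$ near $(y,h)$, we are in case (a) or (b). Then
\eqref{twosided} yields $|y-y'|+|h-h'|\le c|X-X'|$, so $\Psi_r$ is an immersion.
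Finally, let $X'\in\M$ tend to $X$, so that $\Delta_0\to0$. In cases (a) and (b),
$X'$ is the image under $\Psi_r$ of a point tending to $(y,h)$. In case (c) the same
holds after rewriting $X'$ by \eqref{overlap}; here we use that
$\mathcal D\times B_{1/2}$ is open. Thus, near $X$, the set $\M$ is the image of a
neighborhood of $(y,h)$, and so it is embedded.
\end{proof}

\subsection{The model maps}
For a word $\bi=(i_1,\dots,i_m)$ of length $|\bi|=m\ge0$, put
$S_\bi=S_{i_1}\circ\dots\circ S_{i_m}$ and
$S_\bi^*=S_{i_m}\circ\dots\circ S_{i_1}$. The set
$K:=\bigcap_m\bigcup_{|\bi|=m}S_\bi(\overline B_1)$ is Lebesgue negligible and is
contained in $\bigcup_jS_j(B_{1/8})$. For $h\in B_{1/2}$, define
\[
u_{r,h}(x):=\sum_\bi\lambda^{|\bi|}\,b_{r+|\bi|}\otimes e(S_\bi^*h)\otimes
U(S_\bi^{-1}x).
\]
Terms of the same generation have disjoint supports. Each term vanishes on the
supports of its grandchildren and of all later descendants. So at most two terms are
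nonzero at any point, and $u_{r,h}$ is Lipschitz. Outside any neighborhood of $K$ the
sum is finite, so there $u_{r,h}$ is smooth, with bounds uniform in $h$. From the
definition,
\begin{equation}\label{selfsim}
Du_{r,h}=\Psi_r(\cdot,h)\quad\text{in }\mathcal D,\qquad
Du_{r,h}\circ S_j=Du_{r+1,S_jh}\quad\text{in }B_3\setminus K .
\end{equation}
It follows that $Du_{r,h}(B_1\setminus K)\subset\M$. If $|h|\le1/4$, this image lies
in the compact set
\[
\Gamma:=\bigcup_{r=0,1}\Psi_r\Big(\big(\overline B_1\setminus
\textstyle\bigcup_jS_j(B_1)\big)\times\overline B_{1/4}\Big)\subset\M .
\]

The part of $Du_{r,h}$ of generation $m$ has squared $W^{1,2}$-norm at most
$c(\ell\lambda^{n-2})^m$, and the same is true of its first two derivatives in $h$.
Since $\ell\lambda^{n-2}<1$, the map $h\mapsto Du_{r,h}$ is $C^1$ with values in
$W^{1,2}(\R^n)$, and all these functions are supported in $B_R$. For $t,k\in\R^n$ and
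$\sigma\in\R$, define the \emph{Jacobi field}
\begin{equation}\label{jacobi}
\begin{aligned}
J&:=Du_{r,h}\,(t+\sigma x)-\sigma u_{r,h}+\partial_hu_{r,h}\,k\ \in W^{1,2}(B_1;\R^N),\\
DJ&=D^2u_{r,h}\,(t+\sigma x)+\partial_hDu_{r,h}\,k .
\end{aligned}
\end{equation}
Translations and dilations act continuously on $L^2$. Hence
$(t,\sigma,h)\mapsto Du_{r,h}(x+t+\sigma x)$ is $C^1$ with values in $L^2(\R^n)$, for
$|\sigma|<1$. In particular, uniformly for $|h|\le1/8$,
\begin{equation}\label{expansion}
\big\|Du_{r,h+k}(x+t+\sigma x)-Du_{r,h}(x)-DJ(x)\big\|_{L^2(\R^n)}
=o(|t|+|\sigma|+|k|).
\end{equation}
For $x\in B_1\setminus K$, the matrix $DJ(x)$ is tangent to $\M$ at $Du_{r,h}(x)$.

\subsection{The integrand}\label{par:integrand}
Let $\Pi_X$ be the orthogonal projection onto the normal space of $\M$ at $X$. By
\eqref{secant}, $L(\xi)\ge c_*|\xi|^2$ for tangent vectors $\xi$. We can therefore fix
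$\kappa_0$ so large that
\[
\partial^2L+\kappa_0\Pi_X\ge c_*I\qquad\text{for all }X\in\M .
\]
Let $\kappa\ge1$ and $\chi\in C_c^\infty(\Sh;[0,1])$ be parameters, to be chosen in
Proposition \ref{prop:stiff}. The function $\chi$ vanishes at both positions in
\eqref{overlap}. By Lemma \ref{lem:manifold}, the formula
$\tilde\chi(\Psi_r(y,h)):=\chi(y)$ thus defines a smooth function on $\M$. Let $\pi$
be the normal projection of a tubular neighborhood onto $\M$, and set
\[
F_1(X):=L(X)+\tfrac12\big(\kappa_0+\kappa\tilde\chi(\pi X)\big)|X-\pi X|^2 .
\]
On $\Gamma$ we have
\begin{equation}\label{jet}
F_1=L,\qquad\partial F_1=\partial L,\qquad
\partial^2F_1(X)=\partial^2L+\big(\kappa_0+\kappa\tilde\chi(X)\big)\Pi_X .
\end{equation}
By \eqref{secant}, Lemma \ref{lem:ext} applies. It provides a regular integrand $F$
that equals $F_1$ near $\Gamma$. By \eqref{null} and \eqref{jet},
\[
\Div\partial F(Du_{r,h})=0\quad\text{in }B_1\qquad\text{whenever }|h|\le1/4 .
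\]

\section{Linearization and excess decay}\label{sec:decay}

Fix $r$, and fix $h$ with $|h|\le1/8$. All constants are uniform in $r$ and $h$.
Write $\Pi(x):=\Pi_{Du_{r,h}(x)}$ and
\[
A(x):=\partial^2F(Du_{r,h}(x)),\qquad A_0(x):=\partial^2L+\kappa_0\Pi(x).
\]
Until $\kappa$ and $\chi$ are chosen, $c$ is independent of them. By \eqref{jet} and
\eqref{selfsim},
\begin{equation}\label{coefficients}
\begin{gathered}
c_*I\le A_0\le A\le(c+\kappa)I,\qquad|A_0|\le c\qquad\text{a.e.\ in }B_1,\\
A=A_0+\kappa\chi\Pi\qquad\text{in }B_1\setminus B_{1/8}.
\end{gathered}
\end{equation}
Each Jacobi field satisfies $\Pi DJ=0$, so $ADJ=\partial L(DJ)$. By \eqref{null}, it
solves $\Div(ADJ)=0$ in $B_1$.

\subsection{Rigidity of the shell}

\begin{lemma}[Korn-type inequality]\label{lem:korn}
For every $\vphi\in W^{1,2}(\Sh;\R^N)$ there is a Jacobi field \eqref{jacobi} with
\[
\|D\vphi-DJ\|_{L^2(\Sh)}\le c\|\Pi D\vphi\|_{L^2(\Sh)},\qquad
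|t|+|\sigma|+|k|\le c\|D\vphi\|_{L^2(\Sh)}.
\]
\end{lemma}

\begin{proof}
Put $e=e(h)$, and note that $De(h)$ maps $\R^n$ isomorphically onto $e^\perp$. On
$\Sh$ we have $\Psi_r=b_r\otimes W$. Splitting $D\vphi$ into its tangent and normal
parts gives
\begin{equation}\label{split}
D\vphi=b_r\otimes\big(\mathsf a\otimes DU+e\otimes D^2U\,\mathsf v\big)+\Pi D\vphi,
\end{equation}
with $\mathsf a\in L^2(\Sh;e^\perp)$ and $\mathsf v\in L^2(\Sh;\R^n)$.

In the block $b_r$ of $\vphi$, let $\vphi^i$ be the $\R^{n+1}$-valued part that
corresponds to the component $y_i$ of $U$. Let $\vphi^{ij}$ be the scalar product with
$e$ of the part that corresponds to $y_iy_j$. Write $\simeq_m$ for equality up to a
term of $H^{-m}(\Sh)$-norm at most $c\|\Pi D\vphi\|_{L^2(\Sh)}$. Since
$\mathsf a\perp e$, identity \eqref{split} gives
\[
\partial_l\vphi^i\simeq_0\delta_{il}\,\mathsf a,\qquad
\partial_l\vphi^{ij}\simeq_0\delta_{jl}\,\mathsf v_i+\delta_{il}\,\mathsf v_j .
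\]
For $i\ne j$, apply $\partial_i\partial_j=\partial_j\partial_i$ to $\vphi^i$,
$\vphi^{ii}$ and $\vphi^{ij}$. We find, respectively,
\[
\partial_j\mathsf a\simeq_10,\qquad\partial_j\mathsf v_i\simeq_10,\qquad
\partial_i\mathsf v_i\simeq_1\partial_j\mathsf v_j .
\]
By \eqref{necas}, $\mathsf a\simeq_0(\mathsf a)_\Sh$, and this average equals
$De(h)k$ for some $k\in\R^n$. Next, $\vartheta:=\partial_1\mathsf v_1$ satisfies
$D\mathsf v\simeq_1\vartheta I$. Given $j$, choose $i\ne j$. Then
\[
\partial_j\vartheta\simeq_2\partial_j\partial_i\mathsf v_i
=\partial_i\partial_j\mathsf v_i\simeq_20 .
\]
By \eqref{necas} with $m=1$, $\vartheta\simeq_1\sigma$ for a constant $\sigma$. Hence
$D(\mathsf v-\sigma x)\simeq_10$, and \eqref{necas} with $m=0$ gives
$\mathsf v\simeq_0t+\sigma x$ for a constant $t$.

On $\Sh$ we have
$DJ=b_r\otimes\big(De(h)k\otimes DU+e\otimes D^2U\,(t+\sigma x)\big)$. Comparison with
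\eqref{split} proves the first estimate. The monomial components of this formula show
that $|t|+|\sigma|+|k|\le c\|DJ\|_{L^2(\Sh)}$, which proves the second.
\end{proof}

\subsection{The linearized system}

\begin{proposition}[Damping by a stiff shell]\label{prop:stiff}
The parameters $\kappa$ and $\chi$ can be chosen so that the following holds. For
every solution $\vphi\in W^{1,2}(B_{7/8};\R^N)$ of $\Div(AD\vphi)=0$, there is a
Jacobi field with
\[
\|D\vphi-DJ\|_{L^2(B_{1/2})}\le\frac{\lambda^{n/2}}{16}\|D\vphi\|_{L^2(B_{7/8})},
\qquad|t|+|\sigma|+|k|\le c\|D\vphi\|_{L^2(B_{7/8})}.
\]
\end{proposition}

\begin{proof}
We may assume that $\|D\vphi\|_{L^2(B_{7/8})}=1$ and $(\vphi)_{B_{7/8}}=0$. Test the
system with $\zeta^2\vphi$, where $\zeta\in C_c^\infty(B_{7/8})$ equals $1$ on
$B_{3/4}$. We have $A=A_0$ wherever $D\zeta\ne0$. Therefore \eqref{coefficients} and
Poincar\'e's inequality give
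\[
\kappa\int_\Sh\chi|\Pi D\vphi|^2\dx
\le\int\zeta^2\langle AD\vphi,D\vphi\rangle\dx
\le c\int_{B_{7/8}}|D\vphi||\vphi|\dx\le c .
\]
The ellipticity bounds of $A$ depend on $\kappa$ but not on $\chi$. By \eqref{meyers}
and H\"older's inequality, there are $q=q(\kappa)>2$ and $c(\kappa)$ such that
\[
\int_{\Sh\cap\{\chi\ne1\}}|D\vphi|^2\dx\le c(\kappa)\,|\Sh\cap\{\chi\ne1\}|^{1-2/q}.
\]
Given $\kappa$, choose $\chi$ so that the right-hand side is at most $1/\kappa$. Then
$\|\Pi D\vphi\|^2_{L^2(\Sh)}\le c/\kappa$. By Lemma \ref{lem:korn} and Poincar\'e's
inequality, there are a Jacobi field $J$, with $|t|+|\sigma|+|k|\le c$, and a constant
$a\in\R^N$ such that $\psi:=\vphi-J-a$ satisfies
\[
\|\psi\|^2_{W^{1,2}(\Sh)}\le c/\kappa .
\]

Reflect $\psi|_\Sh$ across $\partial B_{1/2}$ and multiply by a cut-off function. This
gives $\tilde\psi\in\psi+W^{1,2}_0(B_{1/2};\R^N)$ that vanishes in $B_{1/4}$ and
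satisfies $\|D\tilde\psi\|^2_{L^2(B_{1/2})}\le c/\kappa$. The map $\psi$ solves the
system in $B_{1/2}$ and $A$ is symmetric, so $\psi$ minimizes the corresponding energy
there. Moreover $A=A_0$ in $B_{1/2}\setminus B_{1/4}$. Hence
\[
c_*\int_{B_{1/2}}|D\psi|^2\dx\le\int_{B_{1/2}}\langle AD\psi,D\psi\rangle\dx
\le\int_{B_{1/2}}\langle A_0D\tilde\psi,D\tilde\psi\rangle\dx\le\frac c\kappa .
\]
Since $c$ is independent of $\kappa$, it remains to take $\kappa$ large.
\end{proof}

This fixes $F$. From now on, constants may depend on it.

\subsection{The nonlinear system}

\begin{proposition}[Excess decay modulo models]\label{prop:decay}
There are $\e_0>0$ and $c_3\ge1$ with the following property. Let $u$ satisfy
\eqref{perturbed} for some $\delta\ge0$, let $|h|\le1/8$, and put
$\mathcal E:=\|Du-Du_{r,h}\|_{L^2(B_1)}$. If $\mathcal E+\delta\le\e_0$, there exist a
map $T(y)=y_0+\vrho y$ and $h'\in B_{1/4}$ such that
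\begin{equation}\label{modulation}
|y_0|+|\vrho-1|+|h'-h|\le c_3(\mathcal E+\delta)\le\lambda/12
\end{equation}
and, for every $j\in\{1,\dots,\ell\}$,
\begin{equation}\label{decay}
\|Du\circ T\circ S_j-Du_{r+1,S_jh'}\|_{L^2(B_1)}\le\tfrac12\mathcal E+c_3\delta .
\end{equation}
\end{proposition}

\begin{proof}
Let $v$ solve $\Div\partial F(Dv)=0$ in $B_1$ with the boundary values of $u$. The
gradients of the models are uniformly bounded, so \eqref{comparison} gives
\[
\|Du-Dv\|_{L^2(B_1)}\le c\delta,\qquad
\mathcal E':=\|Dv-Du_{r,h}\|_{L^2(B_1)}\le\mathcal E+c\delta .
\]
Apply Lemma \ref{lem:lin} with $w=u_{r,h}$. For $\e_0$ small, the resulting map
$\vphi$ satisfies $\|D\vphi\|_{L^2(B_{7/8})}\le2\mathcal E'$. Let $J$ be given by
Proposition \ref{prop:stiff}, with parameters $t,\sigma,k$. Put $h':=h+k$, and let
$T$ be the inverse of $x\mapsto x+t+\sigma x$. Then \eqref{modulation} holds if $c_3$
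is large and $\e_0$ is small. By Lemma \ref{lem:lin}, Proposition \ref{prop:stiff} and
\eqref{expansion},
\[
\|Dv-Du_{r,h'}\circ T^{-1}\|_{L^2(B_{1/2})}
\le c(\mathcal E')^{q/2}+\frac{\lambda^{n/2}}8\mathcal E'+o(\mathcal E')
\le\frac{\lambda^{n/2}}4\mathcal E',
\]
again for $\e_0$ small. We may also assume that $\vrho^{-n/2}\le2$. The ball
$T(S_j(B_1))$ has radius $\vrho\lambda$ and lies in $B_{1/4}$. Changing variables and
using \eqref{selfsim}, we get
\[
\|Dv\circ T\circ S_j-Du_{r+1,S_jh'}\|_{L^2(B_1)}\le\tfrac12\mathcal E' .
\]
Replacing $v$ by $u$ costs at most $c\delta$, and \eqref{decay} follows.
\end{proof}

\section{The singular set and regularity outside it}\label{sec:sing}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $u_0:=u_{0,0}$ and $M:=2+\max_{X\in\Gamma}|X|$. Let $\e\in(0,\e_0/2)$ be small,
to be fixed in terms of $\eta$ and $\beta$. We then take $\delta$ small in terms of
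$\e$, and in particular $\delta\le\min\{\delta_1,\e/(2c_3)\}$.

\smallskip
\emph{Step 1: The tree of balls.} Assume \eqref{perturbed}. Test the difference of
the systems for $u$ and $u_0$ with $u-\phi$, and put
$\mathcal E=\|Du-Du_0\|_{L^2(B_1)}$. We obtain
\[
\Lambda^{-1}\mathcal E^2\le\Lambda\delta\mathcal E
+c\delta(1+\mathcal E)(\mathcal E+\delta).
\]
Hence $\mathcal E\le c\delta\le\e\le1$.

We construct, for every word $\bi$, a map $T_\bi(y)=y_\bi+\vrho_\bi y$ and a point
$h_\bi\in\overline B_{1/8}$, such that $B_\bi:=T_\bi(B_1)\subseteq B_1$ and
\begin{equation}\label{tree}
\mathcal E_\bi:=\|Du\circ T_\bi-Du_{|\bi|,h_\bi}\|_{L^2(B_1)}\le\e .
\end{equation}
For the empty word take the identity and $h=0$. Suppose that $T_\bi$ and $h_\bi$ are
given. The map $\vrho_\bi^{-1}u\circ T_\bi$ satisfies \eqref{perturbed} with the same
$\delta$. Apply Proposition \ref{prop:decay} to it, and set
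\[
T_{\bi j}:=T_\bi\circ T\circ S_j,\qquad h_{\bi j}:=S_jh'\in B_{1/8}.
\]
Then $\mathcal E_{\bi j}\le\e/2+c_3\delta\le\e$, as required. By \eqref{modulation}
and the separation of the points $x_j$,
\begin{equation}\label{geometry}
\overline B_{\bi j}\subset\tfrac14B_\bi,\qquad
\lambda_-\le\frac{\vrho_{\bi j}}{\vrho_\bi}\le\lambda_+,\qquad
\dist(B_{\bi j},B_{\bi j'})\ge\frac\rho4\,\vrho_\bi\quad\text{for }j\ne j',
\end{equation}
where $\lambda_\pm:=\lambda(1\pm2c_3\e)$ and $\frac14B_\bi:=T_\bi(B_{1/4})$.

\smallskip
\emph{Step 2: Proof of} (i). By \eqref{geometry}, the set
\[
\Sigma:=\bigcap_m\bigcup_{|\bi|=m}\overline B_\bi\subset B_{1/4}
\]
is homeomorphic to $\{1,\dots,\ell\}^{\mathbb N}$, so it is a Cantor set. It is
covered by $\ell^m$ balls of radius at most $\lambda_+^m$. A subset of $\Sigma$ of
diameter less than $\rho\lambda_-^m/4$ meets at most one ball of generation $m$, so
it has mass at most $\ell^{-m}$ for the uniform Bernoulli measure. The mass
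distribution principle gives
\[
\frac{\log\ell}{\log(1/\lambda_-)}\le\dimH\Sigma\le\frac{\log\ell}{\log(1/\lambda_+)}.
\]
Since $d=\log\ell/\log(1/\lambda)$, we get $|\dimH\Sigma-d|\le\eta$ for $\e$ small.

If $f=0$, we can use Proposition \ref{prop:decay} with $\delta=0$. Then
$\mathcal E_\bi\le2^{-|\bi|}\e$, and \eqref{modulation} shows that
$c^{-1}\lambda^{|\bi|}\le\vrho_\bi\le c\lambda^{|\bi|}$. The same argument now gives
$\dimH\Sigma=d$.

The monomial components of $U$ show that $E(Du_{r,h};B_1)\ge1/c$ for all $r$ and $h$.
By \eqref{tree}, $E(Du;B_\bi)\ge1/(2c)$ for $\e$ small. Every $x\in\Sigma$ lies in
balls $B_\bi$ of all generations, and $B_\bi\subset B_{2\vrho_\bi}(x)$. Therefore
$\limsup_{\vrho\to0}E(Du;B_\vrho(x))>0$.

\smallskip
\emph{Step 3: Proof of} (ii). Under \eqref{perturbed2}, condition \eqref{perturbed}
holds with
\[
f:=(\partial G-\partial F)(Du)-(\partial G-\partial F)(0)+g-g(0).
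\]
Let $x\in B_{1/2}\setminus\Sigma$. By \eqref{geometry}, there is a longest word $\bi$
with $x\in T_\bi(B_{1/2})$. Put $y:=T_\bi^{-1}x\in B_{1/2}$. Since
$x\notin T_{\bi j}(B_{1/2})$, inequality \eqref{modulation} gives
$|y-x_j|\ge\lambda/3$ for all $j$. Hence $\dist(y,K)\ge\lambda/6$, and
$|D^2u_{|\bi|,h_\bi}|\le c$ in $B_{\lambda/12}(y)$. For $\tau\le\lambda/12$ and
$B:=B_{\tau\vrho_\bi}(x)$, estimate \eqref{tree} yields
\[
E(Du;B)\le c\tau+c\tau^{-n/2}\e,\qquad
|(Du)_B|\le\max_{X\in\Gamma}|X|+c\tau^{-n/2}\e .
\]
Choose $\tau$ and then $\e$, independently of $x$, so that $E(Du;B)<\e_1$ and
$|(Du)_B|\le M-1$. By Lemma \ref{lem:epsreg}, $Du$ is H\"older continuous near $x$ and
$|Du(x)|\le M$. Since $\Sigma$ is negligible, the proof is complete.
\end{proof}

\section{Analytic integrands and local-nonlocal systems}\label{sec:analytic}

In this section $F$, $u_0$, $M$ and $\delta$ are those of Theorem \ref{thm:main}.

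\begin{proof}[Proof of Theorem \ref{thm:entire}]
Let $G$ be the convolution of $F$ with a Gaussian of small variance. It is real
analytic, satisfies \eqref{regular}, and has bounded derivatives of every order
$\ge2$. Since $\partial^2F$ is uniformly continuous,
$\sup|\partial^2G-\partial^2F|\le\delta$ when the variance is small enough. For the
boundary datum, polynomials are dense in $W^{1,2}(B_1;\R^N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Let $Q$ be a polynomial that is close to $F$ in $C^2(\{|\xi|\le M+4\})$, and put
\[
P(\xi):=Q(\xi)+\Big(\frac{|\xi|}{M+3}\Big)^{2m}.
\]
The last term is convex and tends to zero in $C^2(\{|\xi|\le M+2\})$ as $m\to\infty$.
Its Hessian is at least $2m(M+3)^{-2m}|\xi|^{2m-2}I$. For $m$ large, this exceeds
$(1+|\partial^2Q(\xi)|)I$ throughout $\{|\xi|\ge M+4\}$. We can thus arrange that
$\partial^2P\ge(2\Lambda)^{-1}I$ everywhere, with $P$ as close to $F$ in
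$C^2(\{|\xi|\le M+2\})$ as we like.

Let $\zeta\in C_c^\infty(\{|\xi|<M+2\})$ equal $1$ on $\{|\xi|\le M+1\}$. Then
$G:=F+\zeta(P-F)$ is regular and satisfies
$\sup|\partial^2G-\partial^2F|\le\delta$. Let $u$ be the minimizer for $G$ in $B_1$
with datum $u_0$. By Theorem \ref{thm:main}(ii), $|Du|\le M$ in $B_{1/2}$, and so
$\Div\partial P(Du)=0$ there. In $B_{1/2}\setminus\Sigma$, the map $u$ is a solution
with H\"older continuous gradient of an analytic elliptic system. Hence it is real
analytic there \cite[Chapter 6]{Mo66}, and in particular near $\partial B_{1/3}$.

The field $\partial P(Du)$ is bounded and divergence free, and $P$ is strictly
convex. So $u$ is the unique minimizer of $\int_{B_{1/3}}P(Dw)\dx$ in
$u+W^{1,1}_0(B_{1/3};\R^N)$. It remains to replace $u$ by $3u(\cdot/3)$ and $P$ by
$2\Lambda P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mixed}]
Take $\beta=1-s$, and let $G$ be as in Theorem \ref{thm:entire}. Fix
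$\zeta\in C_c^\infty(B_{1/2})$ equal to $1$ on $\Omega:=B_{1/3}$. Consider the
nonempty closed subset of $W^{1,2}(B_1;\R^N)$
\[
\mathcal X:=\big\{w\in u_0+W^{1,2}_0(B_1;\R^N):\
\|Dw-Du_0\|_{L^2(B_1)}\le1,\ |Dw|\le M\text{ a.e.\ in }B_{1/2}\big\}.
\]
For $w\in\mathcal X$, the map $\zeta w$ is compactly supported and Lipschitz, with a
uniform bound. Let $g_w$ be the Riesz potential of order $2-2s$ of $D(\zeta w)$, so
that $(-\Delta)^s(\zeta w)=-\Div g_w$. The kernel is a multiple of $|x|^{2-2s-n}$ and
$\beta<\min\{1,2-2s\}$. Therefore
\[
[g_w]_{C^{0,\beta}(B_1)}\le c,\qquad
\|g_w-g_{w'}\|_{L^2(B_1)}\le c\|Dw-Dw'\|_{L^2(B_1)}.
\]
For $\gamma>0$, let $\mathcal Tw\in u_0+W^{1,2}_0(B_1;\R^N)$ solve
$\Div\big(\partial G(D\mathcal Tw)+\gamma g_w\big)=0$. If $\gamma$ is small, Theorem
\ref{thm:main} shows that $\mathcal T$ maps $\mathcal X$ into itself, and the
monotonicity of $\partial G$ shows that it is a contraction. Let $u$ be its fixed
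point, and put $\tilde u:=\zeta u$ and $\tilde G:=G/\gamma$. Then $\tilde u$ is
Lipschitz on $\R^n$, and
\begin{equation}\label{mixedpotential}
-\Div\partial\tilde G(D\tilde u)+(-\Delta)^s\tilde u=0\qquad\text{in }\Omega .
\end{equation}
By Theorem \ref{thm:main}, the essential discontinuity points of $D\tilde u$ in
$\Omega$ form a Cantor set $\Sigma$ with $|\dimH\Sigma-d|\le\eta$.

It remains to differentiate \eqref{mixedpotential}. A difference quotient $w$ of
$\tilde u$ is bounded on $\R^n$, uniformly in the increment. In any
$\Omega'\Subset\Omega$, for small increments, it solves
$-\Div(\bar ADw)+(-\Delta)^sw=0$, where $\bar A$ has the ellipticity bounds of
$\partial^2\tilde G$. Test with $\psi^2w$, where $\psi\in C_c^\infty(\Omega')$, and use
\[
\big(w(x)-w(y)\big)\cdot\big((\psi^2w)(x)-(\psi^2w)(y)\big)
\ge-\|w\|_{L^\infty}^2\,|\psi(x)-\psi(y)|^2 .
\]
This gives a uniform bound for $\int\psi^2|Dw|^2\dx$. Hence $v:=D\tilde u$ belongs to
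$W^{1,2}_{\rm loc}(\Omega)\cap L^\infty(\R^n)$. Differentiating
\eqref{mixedpotential}, we find that $v$ solves \eqref{mixed}, with $nN$ components.
Here $A(v)$ is block diagonal and consists of $n$ copies of $\partial^2\tilde G(v)$,
so it has all the stated properties.
\end{proof}

\end{document}
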